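\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{specialtheorem}{Theorem}
\renewcommand{\thespecialtheorem}{\Alph{specialtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[]{Einstein Metrics with Prescribed Conformal Infinity beyond Positive Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the compactness and existence theory for conformally compact Einstein 4-manifolds to conformal infinities of negative Yamabe type. The boundary map is proper over an open set containing all non-flat classes of non-negative scalar curvature. For circle-invariant metrics on $B^4$ and $S^1\times B^3$ it is proper with no curvature hypothesis. In particular, every Hopf-invariant conformal class on $S^3$ bounds an Einstein metric on $B^4$. The proofs rest on a uniform estimate near the boundary, valid in all dimensions and for all boundary metrics.
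\end{abstract}

\maketitle

\section{Introduction.}

This paper studies the Dirichlet problem at infinity for Einstein metrics when the boundary data may have negative Yamabe constant.

Let $\bar M$ be a compact, connected, oriented $(n+1)$-manifold, $n\ge3$, with interior $M$ and boundary $Y$. A metric $g$ on $M$ is \emph{AH Einstein} if
\begin{equation}
Ric_g=-ng
\end{equation}
and $\rho^2g$ extends to a $C^2$ metric on $\bar M$ for a defining function $\rho$. The class $[\gamma]$ induced on $Y$ is the \emph{conformal infinity}, and $(M,g)$ is a \emph{filling} of $\gamma$. All conformal infinities in this paper are $C^\infty$, and $\mathcal C$ denotes the space of smooth conformal classes on $Y$.

For $n=3$, let $\mathcal E$ be the space of AH Einstein metrics on $M$, modulo isometries which extend to $C^1$ maps equal to the identity on $Y$. Each class has a representative with smooth compactification \cite{CDLS}, and we use the $C^\infty(\bar M)$ topology. The boundary map is
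\begin{equation}
\Pi:\mathcal E\to\mathcal C .
\end{equation}
Let $\mathcal C^o$ be the set of classes having a representative of non-negative scalar curvature which is not Ricci-flat. The main theorem of Anderson \cite{An2} states that $\Pi$ is proper over $\mathcal C^o$, provided $\pi_1(M,\partial M)=0$ and
\begin{equation}\label{top}
H_2(Y;\mathbb F)\to H_2(\bar M;\mathbb F)\ \text{ is onto for every field }\mathbb F .
\end{equation}
His application is that the classes in the component of $\mathcal C^o$ containing the round $S^3$ have fillings on $B^4$. Chang and Ge \cite{CG} developed a different approach to compactness for positive scalar curvature. Building on it, Loren \cite{Lo} and Mazurowski, Wang, Yao and Zhou \cite{MWYZ} filled the Yamabe-positive classes on $S^3$, equivariantly under free actions of finite groups.

The known fillings of Yamabe-negative classes on $S^3$ come from metrics with special structure, namely self-dual or conformally K\"ahler metrics \cite{Pe,Hi,LL,CL}, and from their perturbations. The difficulty in general is that a sequence of fillings may develop cusps.

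Our main result goes past the positive region in two ways. Let $S^1$ act on $\partial B^4=S^3$ by the Hopf action, and on $\partial(S^1\times B^3)=S^1\times S^2$ by rotation of the first factor. Let $\mathcal C^{S^1}$ be the set of invariant classes, and $\mathcal E^{S^1}\subset\mathcal E$ the set of metrics to which the action extends isometrically.

\begin{specialtheorem}\label{A}
Let $M$ be a $4$-manifold satisfying \eqref{top}.

(i) There is an open set $\mathcal U\subset\mathcal C$, containing $\mathcal C^o$ and depending only on $Y$, over which $\Pi$ is proper.

(ii) If $M=B^4$ or $M=S^1\times B^3$, then $\Pi:\mathcal E^{S^1}\to\mathcal C^{S^1}$ is proper.
\end{specialtheorem}

Part (ii) has no curvature hypothesis. It depends on the fact that $Y/S^1$ is a sphere: the toral black holes discussed in \cite{An2} show that it fails for $M=\R^2\times T^2$.

\begin{specialtheorem}\label{B}
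(i) The set of conformal classes on $S^3$ with a filling on $B^4$ contains an open neighborhood of the set of all classes of non-negative Yamabe constant.

(ii) Every Hopf-invariant conformal class on $S^3$ has an invariant filling on $B^4$. Every $S^1$-invariant conformal class on $S^1\times S^2$ has an invariant filling on $S^1\times B^3$.
\end{specialtheorem}

The neighborhood in (i) contains Yamabe-negative classes with no symmetry. The classes in (ii) have Yamabe constants unbounded below, and include all classes on $S^3$ invariant under the standard $T^2$ action. It also follows that for \emph{every} metric $k$ on $S^2$ there is a complete static vacuum space-time without horizon with conformal infinity $-d\tau^2+k$. In \cite{ACD} this is obtained under a sign condition on the curvature.

Both theorems rest on the following estimate. Recall that near $Y$ a filling of $\gamma$ has the normal form $g=t^{-2}(dt^2+g_t)$, $g_0=\gamma$.

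\begin{specialtheorem}\label{C}
Let $\mathcal K$ be a compact set of smooth metrics on a closed $n$-manifold $Y$, $n\ge3$. There is $t_0>0$ such that every filling of every $\gamma\in\mathcal K$, on any manifold, has its normal form on $Y\times[0,t_0]$. The metrics $dt^2+g_t$ are uniformly equivalent to $dt^2+\gamma$. They are uniformly bounded in $C^k$ for every $k$ if $n$ is odd, and in $C^{n-1,\alpha}$ for every $\alpha<1$ if $n$ is even.
\end{specialtheorem}

Such an estimate is stated in \cite[\S4]{An2} when $n+1$ is even, and the odd-dimensional case is left open there. The later compactness theorems \cite{CG,Lo} require positive scalar curvature. Our proof is independent of \cite[\S4]{An2}. Nor do we use the theorem on extension of symmetries quoted there.

The statement one would most like is that every conformal class on $S^3$ has a filling on $B^4$. We neither prove nor disprove it. The set $\mathcal U$ is not explicit, and circle actions on $S^3$ which are not free are not treated.

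The proof of Theorem \ref{C}, in \S3, uses the boundary function of Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}. Comparing this function with the extremals of the Sobolev inequality is an idea of \cite{CG}, used in \cite{CG,Lo,MWYZ} to prove Liouville theorems for blow-up limits. We apply it instead to the original metrics, with a base point tending to the boundary, so that no boundary regularity of a limit is needed.

Theorem \ref{A} is proved in \S4 and \S5. For part (ii), we use that the quotient by the circle satisfies the null energy condition. As in topological censorship \cite{GSWW}, this gives barriers for minimal surfaces. If a cusp forms, the barriers push a least area sphere down the cusp, where it violates the Gauss--Bonnet theorem. Theorem \ref{B} follows in \S6 by the degree argument of \cite{An2}, in a finite-dimensional equivariant form close to that of \cite{Lo}.

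\section{Background Results}

Let $P$ be the Schouten tensor of $\gamma$, and $J=\tr P=s_\gamma/2(n-1)$. By \cite{CDLS,FG}, a filling of $\gamma$ has the form
\begin{equation}\label{nf}
g=t^{-2}(dt^2+g_t),\qquad g_t=\gamma-t^2P+O(t^3),
\end{equation}
on a collar whose size may depend on $g$. The family $g_t$ is smooth up to $t=0$ for $n$ odd. For $n$ even it is polyhomogeneous, with first logarithmic term $t^n\log t$. We extend $t$ to $M$ by letting $\log t$ grow as the distance from a small collar. Then $\log t$ is $1$-Lipschitz. The \emph{width} of $g$ is $\sup_Mt$. Changing the representative $\gamma$ by a fixed factor changes $t$ by a bounded factor.

For an asymptotically hyperbolic metric with defining function $x$, let $C^{k,\alpha}_\mu=x^\mu C^{k,\alpha}$, with H\"older norms taken in the complete metric. Fix $\alpha\in(0,1)$ and $\delta=5/2$, and put $\mathcal R(g)=Ric_g+ng$. The model metric
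\begin{equation}
g_\gamma=x^{-2}(dx^2+\gamma-x^2P)
\end{equation}
satisfies $\mathcal R(g_\gamma)=O(x^3)$.

Let $\hat g$ be a smoothly conformally compact, asymptotically hyperbolic metric on a manifold $Z$, with $Ric_{\hat g}<0$. Let $\mathcal F(h)$ be $\mathcal R(\hat g+h)$ plus the DeTurck term, which vanishes when the identity $(Z,\hat g+h)\to(Z,\hat g)$ is harmonic. Then
\begin{equation}\label{F}
\mathcal F(h)=\mathcal R(\hat g)+Lh+\mathcal Q(h),\qquad L=\tfrac12(\Delta_L+2n),
\end{equation}
where $\|\mathcal Q(h)\|_{C^{0,\alpha}_\delta}\le C\|h\|_{C^{2,\alpha}}\|h\|_{C^{2,\alpha}_\delta}$ for small $h$. Small zeros of $\mathcal F$ in $C^{2,\alpha}_\delta$ are Einstein \cite[Lemma 2.2]{GL}.

We use the following facts from \cite[Theorem C, Proposition 6.5]{Le}. For $0<\mu<n$, the operator $L:C^{2,\alpha}_\mu\to C^{0,\alpha}_\mu$ is Fredholm. Its kernel is the $L^2$ kernel $K$, and its range is the annihilator of $K$. If $0<\mu'<\mu<n$, $h\in C^{2,\alpha}_{\mu'}$ and $Lh\in C^{0,\alpha}_\mu$, then $h\in C^{2,\alpha}_\mu$. In particular
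\begin{equation}\label{fred}
\|h\|_{C^{2,\alpha}_\delta}\le C\big(\|Lh\|_{C^{0,\alpha}_\delta}+\|h\|_{C^0}\big).
\end{equation}
Also, $\nabla^*\nabla-Ric$ on vector fields is an isomorphism $C^{k+2,\alpha}_\mu\to C^{k,\alpha}_\mu$ for $-1<\mu<n+1$.

\begin{lemma}\label{gauge}
There are $\eps,C>0$, locally uniform in $\hat g$, with the following property. Suppose $g'-\hat g\in C^{4,\alpha}_\delta$ and $\|g'-\hat g\|_{C^{4,\alpha}}\le\eps$. Then there is a unique harmonic map $\Psi=\exp V:(Z,g')\to(Z,\hat g)$ with $V$ small in $C^{2,\alpha}$. It is a diffeomorphism, $V\in C^{5,\alpha}_\delta$, and $h=\Psi_*g'-\hat g$ satisfies
$$\|h\|_{C^{2,\alpha}_\delta}\le C\big(\|\mathcal R(g')\|_{C^1_\delta}+\|\mathcal R(\hat g)\|_{C^1_\delta}+\|g'-\hat g\|_{C^{4,\alpha}}\big).$$
\end{lemma}

\noindent{\bf Proof:}
The tension field of $\exp V$ depends smoothly on $(V,g')$, and its linearization in $V$ is $-(\nabla^*\nabla-Ric)$. The contraction principle in weight $0$ gives $V$ and its uniqueness, with $\|h\|_{C^{3,\alpha}}\le C\|g'-\hat g\|_{C^{4,\alpha}}$. The nonlinear terms have Lipschitz constant $O(\eps)$ in weight $\delta$ as well, so the iteration also converges in that weight. Thus $h\in C^{2,\alpha}_\delta$ and $\mathcal F(h)=\Psi_*\mathcal R(g')$. Apply \eqref{fred} to \eqref{F} and absorb $\mathcal Q(h)$.
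\qed

\section{Compactness I: Boundary Behavior.}

In this section we prove Theorem \ref{C}. Write $2^*=2n/(n-2)$ and $m_n=2^{-n}\vol S^n$. The sharp Sobolev inequality of Aubin and Talenti on $\R^n$ reads
\begin{equation}\label{sob}
n(n-2)\,m_n^{2/n}\,\|v\|_{L^{2^*}}^2\le\int|dv|^2 .
\end{equation}
Its non-negative extremals with $\int v^{2^*}=m_n$ are the functions $e^{-(n-2)b_\xi/2}$, where
$$b_\xi(z)=\log\frac{s^2+|z-a|^2}{s},\qquad \xi=(a,s)\in\mathbb H^{n+1}=\R^n\times\R_+ .$$
For fixed $z$, $b_\xi(z)$ is a Busemann function of $\xi$. Hence $\sup_z|b_\xi-b_{\xi'}|=\dist(\xi,\xi')$.

For $p$ in a filling $(M,g)$, let $\Theta(p)$ be the limit as $R\to\infty$ of the ratio of $\vol B_p(R)$ to the volume of a hyperbolic $R$-ball. By Bishop--Gromov, this ratio lies between $\Theta(p)$ and $1$ for all $R$. The next lemma is essentially due to \cite{LQS}; the passage through distributions is as in \cite{MWYZ}.

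\begin{lemma}\label{bf}
The function $\dist(p,\cdot)+\log t$ has Lipschitz boundary values $\beta_p$ on $Y$. The function $v_p=e^{-(n-2)\beta_p/2}$ satisfies, weakly,
\begin{equation}\label{sub}
-\Delta_\gamma v_p+\tfrac{n-2}{2}Jv_p\le n(n-2)v_p^{2^*-1},\qquad\text{and}\qquad \int_Yv_p^{2^*}=m_n\Theta(p)\le m_n .
\end{equation}
\end{lemma}

\noindent{\bf Proof:}
Constants in this proof may depend on $g$ and $p$. Let $r=\dist(p,\cdot)$ and $\phi=r+\log t$, on a small collar not containing $p$. Along a minimizing geodesic from $p$ put $z=-(\log t)'$. Then $z\ge0$ on entering the collar, and $z'=(1+O(t^2))(1-z^2)$ by \eqref{nf}. So the geodesic stays in the collar and
$$(\log(1-z^2))'=(2+O(t^2))(\log t)' ,$$
which gives $1-z^2\le Ct^2$.

Let $d$ be the differential along $Y$, with norms taken in $g_t$. Where $r$ is differentiable, $z=1-t\phi_t$ and $1-z^2=t^2|d\phi|^2$. Hence
\begin{equation}\label{eik}
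|d\phi|\le C,\qquad \phi_t=\tfrac t2|d\phi|^2+O(t^3).
\end{equation}
Thus $\beta=\beta_p$ exists and $|\phi-\beta|\le Ct^2$. In the collar, $B_p(R)=\{t>e^{\phi-R}\}$. So $e^{-nR}\vol B_p(R)\to\frac1n\int e^{-n\beta}$, which is the volume identity.

Since $\Delta_g(-\log t)=n+t^2J+O(t^3)$, the distributional inequality $\Delta_gr\le n\coth r$ gives
$$\Delta_g\phi\le t^2\big(2ne^{-2\beta}-J+O(t)\big).$$
Let $\eta\in C_c^\infty(\R_+)$ be non-negative with integral $1$, and put $\eta_\eps=\eps^{-1}\eta(t/\eps)$. Testing with $t^{n-1}\eta_\eps\psi$, for Lipschitz $\psi\ge0$, we obtain
\begin{equation}\label{weak}
-\int\Big[\phi_t\,t^{1-n}\partial_t(t^{n-1}\eta_\eps\psi)+\eta_\eps\langle d\phi,d\psi\rangle\Big]\le\int\eta_\eps\psi\big(2ne^{-2\beta}-J+O(t)\big),
\end{equation}
where the measure is $dv_{g_t}dt$.

First take $\psi=C\eps^2-(\phi-\beta)$. By \eqref{eik} we get $\int\eta_\eps\langle d\phi,d(\phi-\beta)\rangle\le C\eps^2$. Since $d(\phi-\beta)\to0$ weakly, it follows that $\int\eta_\eps|d(\phi-\beta)|^2\to0$, for every choice of $\eta$.

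Now take $\psi$ independent of $t$, insert \eqref{eik} in \eqref{weak}, and let $\eps\to0$. As $\int t\eta_\eps'\,dt=-1$, the limit is the weak form of
$$\Delta_\gamma\beta-\tfrac{n-2}2|d\beta|^2+J\le2ne^{-2\beta}.$$
This is equivalent to the inequality in \eqref{sub}.
\qed\medskip

Three facts follow directly from the definition of $\beta_p$. First, $|\beta_p-\beta_{p'}|\le\dist(p,p')$. Second, given $p$, $y$ and $R>0$, there is $p'$ with
\begin{equation}\label{ray}
\dist(p,p')=R,\qquad\beta_{p'}(y)=\beta_p(y)-R;
\end{equation}
take $p'$ on a ray from $p$ to $y$. Third, $\min\beta_p=\log t(p)$. Let $\pi(p)\in Y$ be a Borel choice of minimum point, equal to the normal projection near $Y$.

Now let $\gamma_i\to\gamma$ smoothly, let $(M_i,g_i)$ be fillings of $\gamma_i$, and let $p_i\in M_i$ satisfy $\tau_i=t(p_i)\to0$. Use the coordinates $\kappa_i(z)=\exp^{\gamma_i}_{\pi(p_i)}(\tau_iz)$, $z\in\R^n$.

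\begin{lemma}\label{bubble}
$\Theta(p_i)\to1$, and $\beta_{p_i}\circ\kappa_i-\log\tau_i\to b_{(0,1)}$ in measure on compact sets.
\end{lemma}

\noindent{\bf Proof:}
Put $v_i=\tau_i^{(n-2)/2}v_{p_i}\circ\kappa_i$, so that $0<v_i\le1=v_i(0)$. The rescaled boundary metrics converge to the Euclidean metric, and $\Delta v_i\ge-C$ by \eqref{sub}. Thus $v_i$ is bounded in $H^1_{loc}$. A subsequence converges, weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$, to a function $0\le v\le1$ with
$$-\Delta v\le n(n-2)v^{2^*-1},\qquad\int v^{2^*}\le m_n\liminf\Theta(p_i).$$
By the mean value inequality for $v_i$, the average of $v$ over $B_0(\rho)$ is at least $1-C\rho^2$. In particular $v\not\equiv0$.

Test the inequality for $v$ with $\chi_R^2v$, where $\chi_R$ is a standard cutoff at scale $R$. The error $\int|d\chi_R|^2v^2$ is at most $C\|v\|^2_{L^{2^*}(|z|>R)}$, which tends to $0$. Hence $\int|dv|^2\le n(n-2)\int v^{2^*}$, and \eqref{sob} gives $\int v^{2^*}\ge m_n$.

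So $\Theta(p_i)\to1$ and $v$ is an extremal. Since $v\le1=v(0)$, it is the extremal with $\xi=(0,1)$.
\qed

\begin{proposition}\label{hyp}
A subsequence of $(M_i,g_i,p_i)$ converges smoothly to a hyperbolic space $H$. The maps $\Xi_i(p)=(\kappa_i^{-1}\pi(p),t(p)/\tau_i)$ converge locally uniformly to an isometry $H\to\mathbb H^{n+1}$.
\end{proposition}

\noindent{\bf Proof:}
Lemma \ref{bubble} applies to every sequence $p_i'$ at bounded distance from $p_i$. So all balls centered at such points have almost maximal volume. By \cite[Theorem 3.2]{An1} the harmonic radius is bounded below, and there is a smooth complete limit $H$. Its balls have maximal volume, so $H$ is hyperbolic space.

For such $p_i'$ we have $v_{p_i'}\ge cv_{p_i}$, so the measure $v_{p_i'}^{2^*}$ has definite mass in $\kappa_i(B_0(1))$. On the other hand, by Lemma \ref{bubble} and \eqref{sub}, all but an arbitrarily small part of its mass lies within $O(\tau_i)$ of $\pi(p_i')$. Hence $\Xi_i(p_i')$ stays in a compact set. If it converges to $\xi$, Lemma \ref{bubble} shows that
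$$\beta_{p_i'}\circ\kappa_i-\log\tau_i\to b_\xi$$
in measure. As $\beta_p$ is $1$-Lipschitz in $p$, a subsequence of $\Xi_i$ therefore converges locally uniformly to a $1$-Lipschitz map $\Xi:H\to\mathbb H^{n+1}$.

Pass to a further subsequence, using a countable dense subset of $H$. Then for almost every $z$, $\beta_p(\kappa_iz)-\log\tau_i$ converges to $b_{\Xi(p)}(z)$ locally uniformly in $p$. By \eqref{ray}, for $p\in H$ and $R>0$ there is $p'$ at distance $R$ from $p$ with $b_{\Xi(p')}(z)=b_{\Xi(p)}(z)-R$. Since $\Xi$ is $1$-Lipschitz, $\Xi(p')$ is the point at distance $R$ along the ray from $\Xi(p)$ to $z$.

These points are dense in the sphere of radius $R$, so $\Xi$ maps each closed ball onto a closed ball of the same radius. A $1$-Lipschitz surjection between isometric compact spaces is an isometry.
\qed\medskip

\noindent{\bf Proof of Theorem \ref{C}.}
Constants now depend only on $\mathcal K$ and the order of differentiation.

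\emph{Step 1. An almost isometric collar.}
For $t(p)$ small, push forward the measure $\chi(\dist(p,\cdot))dv_g$ by $(\pi,t)$, where $\chi$ is a fixed bump function, constant near $0$. Let $\Phi(p)$ be its center of mass with respect to $g_\gamma$. Derivatives in $p$ fall on the kernel, so $\Phi$ is smooth. For an isometry of hyperbolic space the construction returns that isometry.

Hence, by Proposition \ref{hyp}, for each $\eps>0$ there is $x_0>0$ with the following property. On $\{t<2x_0\}$, the map $\Phi$ is within $\eps$ of $(\pi,t)$, and $\Phi^*g_\gamma$ is within $\eps$ of $g$ in $C^7$. By \eqref{nf}, $(\pi,t)$ itself has these properties on a much smaller collar depending on $g$. There we interpolate by a cutoff in $\log t$, so that $\Phi=(\pi,t)$ near $Y$.

Over $Y\times(0,x_0)$, the map $\Phi$ is a proper local diffeomorphism which is one-to-one near $Y$. So it is a diffeomorphism. In this collar
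$$\|g-g_\gamma\|_{C^5}\le C\eps,$$
and $g-g_\gamma\in C^5_\delta$, so far without a uniform bound.

\emph{Step 2. Uniform decay.}
Let $\lambda(r)>0$ be smooth, with $\lambda''>0$ and $\lambda=e^{|r|}$ for $|r|\ge1$. For a fixed large $\Lambda$, the metric
$$\hat g=dr^2+\Lambda^2\lambda(r)^2\gamma-P$$
on $Y\times\R$ has negative Ricci curvature. It equals $g_\gamma$ for $r\ge1$, with $x=\Lambda^{-1}e^{-r}$.

Fix $\eps$ small and apply Lemma \ref{gauge} to $g'=\hat g+\chi_0(g-g_\gamma)$. Here $\chi_0$ is a cutoff in $\log x$, equal to $1$ for $x\le x_0/4$ and to $0$ for $x\ge x_0/2$. Since $\mathcal R(g')=0$ for $x\le x_0/4$, the right side of the estimate is uniformly bounded. We obtain a collar of uniform size in which $g=g_\gamma+h$, $\mathcal F(h)=0$, and $h$ is bounded in $C^{2,\alpha}_\delta$. By interior estimates, $h$ is bounded in every $C^k_\delta$.

\emph{Step 3. Tangential derivatives.}
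We claim that $\partial_y^jh$ is bounded in every $C^k_\delta$, for all $j$. Suppose this holds below order $j$. Since $x\partial_y$ has bounded length, $\partial_y^jh$ is bounded in every $C^k_{\delta-1}$.

In the frame $dx/x,dy/x$, the equation $\mathcal F(h)=0$ involves only $x\partial_x$ and $x\partial_y$, which commute with $\partial_y$. Its coefficients are smooth up to $x=0$. Differentiate it $j$ times and multiply by a cutoff $\zeta(x,y)$. The commutator with $\zeta$ gains a factor $x$, and terms which are nonlinear in $h$ are $O(x^{2\delta-1})$. Thus $L(\zeta\partial_y^jh)$ is bounded in $C^{0,\alpha}_\delta$. Both $\delta-1$ and $\delta$ lie in $(0,n)$, so the regularity statement of \S2 and \eqref{fred} prove the claim.

\emph{Step 4. The normal form.}
Write $t=e^wx$ and $\bar g=x^2g$. The equation $|d\log t|_g=1$ becomes
$$2\langle dx,dw\rangle_{\bar g}+x|dw|^2_{\bar g}=x^{-1}(1-|dx|^2_{\bar g}),\qquad w|_{x=0}=0 .$$
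By Step 3, its coefficients are continuous in $x$ and uniformly smooth in $y$, and the right side is $O(x^{\delta-1})$. The method of characteristics, with $x$ as time, solves it on a uniform interval. The normal coordinates are $x(1+O(x^\delta))$ and $y+O(x^{\delta+1})$. So on a uniform collar
\begin{equation}\label{unif}
g_t=\gamma-t^2P+O(t^{\delta}),
\end{equation}
uniformly, and with all derivatives in $t\partial_t$ and $\partial_y$.

In this gauge the tangential Einstein equation is \cite{FG}
$$t\partial_t(t\partial_t-n)g_t-\tr_{g_t}(t\dot g_t)g_t=t^2\big(\dot g_tg_t^{-1}\dot g_t-\tfrac12\tr_{g_t}(\dot g_t)\dot g_t+2Ric_{g_t}\big).$$
The linearization of the left side at $\gamma$ is $t\partial_t(t\partial_t-n)$ on trace-free tensors and $t\partial_t(t\partial_t-2n)$ on multiples of $\gamma$. If $g_t$ has an expansion with remainder $O(t^\mu)$, all the other terms have one with remainder $O(t^{\mu+2})$.

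Integrating the ODE thus improves the expansion by two orders. The constants of integration are determined by data at $t=t_0$, and so are bounded. Starting from \eqref{unif}, we find that the coefficients and remainders of the Fefferman--Graham expansion are uniformly bounded to every order. The form of that expansion, recalled in \S2, gives the theorem.
\qed

\section{Compactness II: Interior Behavior.}

We first bound the width, and then rule out orbifold points.

\begin{proposition}\label{width}
Let $\gamma_i\to\gamma$ smoothly, with $[\gamma]\in\mathcal C^o$, and let $(M_i,g_i)$ be fillings of $\gamma_i$. Then $Y$ is connected and the widths of the $g_i$ are bounded.
\end{proposition}

\noindent{\bf Proof:}
We may assume that $s_\gamma\ge0$, and that $\gamma$ is not Ricci-flat on a component $Y_0$. Along the normal geodesic from $y\in Y_0$, let $I+U$ be the shape operator of the level sets of $t$, and put $\psi=t^{-2}\tr U$. Up to the first focal point, the Riccati equation gives
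$$\psi(0)=J(y),\qquad\psi'=t^{-3}|U|^2\ge t\psi^2/n .$$
By \eqref{unif}, $U=t^2P+O(t^{5/2})$ uniformly. Hence
\begin{equation}\label{psi}
\psi(t_0)\ge J(y)+\int_0^{t_0}t\,\big(|P(y)|-Ct^{1/2}\big)_+^2\,dt .
\end{equation}
Suppose the right side is at least $c>0$ on $Y_0$ for large $i$. Then every such geodesic has a focal point with $t^2\le t_0^2+2n/c$. So all of $M_i$ lies within bounded distance of the collar of $Y_0$, which proves both statements.

If $s_\gamma\not\equiv0$ on $Y_0$, a conformal change makes $J>0$ there, and we are done. Otherwise $P\ne0$ on a closed ball $D\subset Y_0$. Choose $\varphi$ with $\Delta\varphi=-1$ on $Y_0\setminus D$, and use the representatives $e^{2\eps\varphi}\gamma_i$. The constants $t_0$ and $C$ in \eqref{psi} can be chosen independent of $\eps\in[0,1]$. For small $\eps$, the limit metric has $J>0$ off $D$. On $D$ it has $J\ge-C\eps$, while the integral in \eqref{psi} has a positive lower bound independent of $\eps$.
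\qed\medskip

From now on $n=3$. We call $\{t\ge t_0\}$ the \emph{core}.

\begin{lemma}\label{ale}
If $M$ satisfies \eqref{top}, then no non-flat Ricci-flat ALE $4$-manifold embeds in $M$.
\end{lemma}

\noindent{\bf Proof:}
We use the Hitchin--Thorpe inequality, as in \cite{An2,Lo}. Let $E\subset M$ be a compact truncation of such a manifold, with $\partial E=S^3/\Gamma$. By volume comparison $\Gamma\ne1$. The group $\pi_1E$ is finite, and the universal cover has one end by the splitting theorem. So $\pi_1(\partial E)\to\pi_1E$ is onto, and $H_3(E;\mathbb F)=0$.

By \eqref{top} the intersection pairing on $H_2(M;\mathbb F)$ vanishes. So it vanishes on $H_2(E;\mathbb F)$, and we have an exact sequence
$$0\to H_2(E,\partial E;\mathbb F)\to H_1(\partial E;\mathbb F)\to H_1(E;\mathbb F)\to0 .$$
Taking $\mathbb F=\mathbb Q$ shows that $\chi(E)=1$ and that the signature is $\tau(E)=0$. For any $\mathbb F$, duality and $\chi(E)=1$ then show that the outer terms have equal dimension. Thus $\Gamma^{ab}\otimes\mathbb F$ has even dimension for every $\mathbb F$.

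In the classification of spherical space forms, $\Gamma^{ab}$ is cyclic unless $\Gamma=D^*_{4k}\times\Z_m$, with $k$ even and $m$ odd. In that case $\Gamma^{ab}=\Z_2^2\times\Z_m$. Hence $\Gamma$ is the binary icosahedral group, or $D^*_{4k}$ with $k$ even. Up to orientation, $S^3/\Gamma$ is then the link of a hyperk\"ahler ALE space with $b_2=r\ge4$ \cite{Kr}.

A Ricci-flat ALE space satisfies $2(\chi-1/|\Gamma|)\ge3|\tau-\eta|$, where $\eta$ is the eta invariant of the link \cite{Na}. Applied to the hyperk\"ahler space, this gives $3|\eta|\ge r-2+2/|\Gamma|>2$. Applied to $E$, it gives $3|\eta|<2$, a contradiction.
\qed

\begin{proposition}\label{limit}
Let $M$ satisfy \eqref{top}, with $Y$ connected. Let $g_i$ be fillings on $M$ of metrics $\gamma_i\to\gamma$. Then a subsequence, based in the collar, converges smoothly to a complete Einstein manifold $(N,g)$, with smooth convergence of the compactified collars. The core of $N$ has $\int|Rm|^2<\infty$. If the widths are bounded, the subsequence converges in $\mathcal E$. If they tend to infinity, the core of $N$ is non-compact.
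\end{proposition}

\noindent{\bf Proof:}
The collars converge by Theorem \ref{C}. The Chern--Gauss--Bonnet formula on the core has bounded boundary terms, so $\int|Rm|^2$ over the core is bounded. By volume comparison there is no collapse at bounded distance from the collar.

If the curvature were unbounded at bounded distance, rescaling at points of almost maximal curvature would give a complete non-flat Ricci-flat manifold with Euclidean volume growth and $L^2$ curvature. It is ALE by \cite{BKN}, and it embeds in $M$, contrary to Lemma \ref{ale}. The remaining statements follow from Cheeger--Gromov compactness.
\qed

\section{Properness of the Boundary Map.}

\noindent{\bf Proof of Theorem \ref{A}(i).}
If $Y$ is connected, let $\mathcal U$ be the set of classes with a neighborhood on which the widths of all fillings are bounded, the representatives being normalized by a fixed volume form. This set is open. It contains $\mathcal C^o$ by Proposition \ref{width}, and $\Pi$ is proper over it by Proposition \ref{limit}. If $Y$ is disconnected, Proposition \ref{width} gives a neighborhood of $\mathcal C^o$ with no fillings at all.
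\qed\medskip

The rest of this section proves part (ii). Let $g_i\in\mathcal E^{S^1}$ have invariant boundary metrics $\gamma_i\to\gamma$. If the widths are bounded along a subsequence, we conclude by Proposition \ref{limit}, since the isometric actions subconverge. So suppose that the widths tend to infinity, and let $(N,g)$ be the limit. We will reach a contradiction.

\subsection{The action on the limit}
On $B^4$, the fixed set of each $\Z_p\subset S^1$ is a closed submanifold of the interior which is $\Z_p$-acyclic, by Smith theory. So it is a point, and the action is free apart from one fixed point. On $S^1\times B^3$ every orbit generates $\pi_1$, so the action is free.

Let $X_i$ be the Killing field generating the action. In normal coordinates it is independent of $t$, so it is bounded on $\{t=t_0\}$. For any Killing field $X$, the length $u=|X|$ satisfies
\begin{equation}\label{boch}
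\Delta u^2=2|\nabla X|^2+6u^2 .
\end{equation}
Hence $X_i$ is bounded on the core, and a subsequence converges to a Killing field $X$ generating a circle action on $N$. Nearby actions are conjugate \cite{GK}, so this action is free apart from at most one fixed point $o$.

Compare $u^2$ with the radial solution of $\Delta\zeta=6\zeta$ on $\mathbb H^4$, using \eqref{boch} and Laplacian comparison. This gives a constant $R_0$ such that
\begin{equation}\label{grow}
\sup_{B_p(R_0)}u\ge e\,u(p)\qquad\text{for all }p\in N .
\end{equation}
Since $u$ is bounded on the core, iteration gives $u\le Ct^{-c}$ there, for some $c>0$.

The theorem of Cheeger and Tian \cite[Theorem 0.8]{CT} says that on an Einstein $4$-manifold with $|Ric|\le3$, smallness of $\int_{B(1)}|Rm|^2$ bounds the curvature on $B(\frac12)$, with no assumption on the volume. So the curvature of $N$ is bounded, with all its derivatives. By elliptic estimates, $|\nabla X|\to0$ as $t\to\infty$.

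Let $(Q,q)$ be the quotient of the core of $N$, with $o$ removed. It is an oriented Riemannian $3$-manifold whose boundary $\Sigma_0$ is a sphere. Taking $t_0$ small, we may assume that $\Sigma_0$ is strictly convex. Fix a large $T_0$, and let $Q'=\{t\ge T_0\}\subset Q$.

We use the notation of the Appendix: $f=\log u$, $F$ is the curvature of the circle bundle, and $b=u|F|$. The closed form $u^3*F$ extends smoothly over the fixed point, as $\pm*(X^\flat\wedge dX^\flat)$, and it annihilates $X$. So it is exact on each $(M,g_i)$. Passing to the limit, we may write
$$u^3*F=d\omega .$$

\begin{lemma}\label{ratio}
On $Q'$, the functions $|df|$ and $b$ are bounded. Moreover $df$, $uF$ and the curvature of $q$ have bounded derivatives of all orders.
\end{lemma}

\noindent{\bf Proof:}
We first bound the flux of $F$. Let $I$ be an open interval, and let $0\le\eta\le|I|$ be a primitive of its indicator function. Apply Stokes' theorem to $\eta(\omega)F$ on the quotient of the core of $g_i$. The integral of $|F|$ over the boundary is bounded, by Theorem \ref{C}. Over small spheres around the fixed point it tends to $2\pi$. Since $d\omega\wedge F=ub^2dv_q$, we obtain in the limit
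\begin{equation}\label{flux}
\int_{\{\omega\in I\}}ub^2\,dv_q\le C|I| .
\end{equation}

Suppose that $\mu=|\nabla X|/u$ is unbounded on $Q'$. By point-picking, there are $p_j\to\infty$ in $N$ and $R_j\to\infty$ such that $\mu_j=\mu(p_j)\to\infty$ and $\mu\le2\mu_j$ on $B_{p_j}(R_j/\mu_j)$. Put $u_j=u(p_j)$. Pull back by $\exp_{p_j}$, rescale lengths by $\mu_j$, and normalize $X$ to have length $1$ at the origin.

In the limit we obtain a Killing field on flat $\R^4$ which has no zeros and is not parallel. Up to a Euclidean motion, it is a screw motion
$$a_1(x_1\partial_2-x_2\partial_1)+a_2\partial_3,\qquad a_1a_2\ne0 .$$
Its length and twist potential are given by $u^2=a_2^2+a_1^2(x_1^2+x_2^2)$ and $\omega=\pm2a_1a_2x_4$.

For large $j$, a small fixed ball around the origin in the slice $\{x_3=0\}$ maps to $Q$ by a local isometry, for the rescaled quotient metrics. In this ball, the set $\{du\wedge d\omega=0\}$ is a curve close to the $x_4$-axis, and $\omega$ is strictly monotone along it. Both $u$ and $\omega$ are functions on $Q$. So a point of this curve is the only preimage of its image. By path lifting, the map is injective on a smaller fixed ball around that point.

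We thus have an embedded ball in $Q$ of radius $c/\mu_j$, on which $u\sim u_j$ and $b\sim\mu_j$. The oscillation of $\omega$ on it is at most $Cu_j^2$, because $|d\omega|=u^2b$. Now \eqref{flux} gives $u_j/\mu_j\le Cu_j^2$. This says that $|\nabla X|(p_j)=\mu_ju_j\ge c$, a contradiction.

So $\mu$ is bounded. The Killing equation $\nabla^2X=Rm*X$ then gives $|\nabla^kX|\le C_ku$ for all $k$, and the lemma follows from O'Neill's formulas.
\qed

\subsection{Least area spheres}
Let $\sigma$ be the distance from $\Sigma_0$ in the \emph{optical metric} $u^{-2}q$. It is a proper function on $Q$, since $u$ is bounded and vanishes linearly at $o$.

\begin{lemma}\label{barrier}
(i) If the restriction of $\sigma$ to a surface $S\subset Q$ attains its minimum at an interior point $p$ of $S$, then $S$ has non-zero mean curvature at $p$.

(ii) On $Q'$, $c/u\le\sigma\le C/u$.
\end{lemma}

\noindent{\bf Proof:}
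(i) Take a shortest optical geodesic from $\Sigma_0$ to $p$. It minimizes the distance from $\Sigma_0$ to $S$, so it has no focal point of $\Sigma_0$, up to and including $p$. By \eqref{ray2}, the quantity $H/u$ of the optically parallel surfaces is non-decreasing as one moves inward along it. Here $H$ is taken with respect to the normal pointing toward $\Sigma_0$. As $H>0$ on $\Sigma_0$, the parallel surface through $p$ has $H>0$. It touches $S$ from the outside, so $H_S(p)>0$.

(ii) The optical gradient of $1/u$ has length $|df|$, which is bounded on $Q'$. This gives the lower bound. For the upper bound, use \eqref{grow} repeatedly, until reaching a fixed compact subset of $Q$. Each step multiplies $u$ by at least $e$. By Lemma \ref{ratio}, a step starting at $p$ has optical length at most $C/u(p)$. Now sum the geometric series.
\qed\medskip

Choose $T_1$ so large that $\{\sigma\ge T_1\}$ lies in the disjoint union of $Q'$ and, if $o$ exists, a small punctured ball $O$ around $o$. Add the point $o$ to $Q$, and change $q$ within $O\cap\{\sigma>T_1\}$ so that it becomes smooth. Fix a proper ray from $\Sigma_0$ to infinity. Call a map $S^2\to Q$ \emph{essential} if it has non-zero intersection number with this ray. The sphere $\Sigma_0$ is essential; let $A_0$ be its area.

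Since $Q'$ has bounded curvature, its injectivity radius decays at most exponentially with distance. As $u\le Ct^{-c}$, it is at least $cu^{K_0}$ for some $K_0>0$. Let $\varphi:\R\to\R$ be smooth, zero on $(-\infty,0]$, strictly increasing on $[0,\infty)$, and linear of slope greater than $2K_0$ on $[1,\infty)$. For small $\eps$ put
$$\phi_\eps=\varphi(\log(\eps/u))\ \text{ on }Q',\qquad\phi_\eps=0\ \text{ elsewhere},\qquad q_\eps=e^{\phi_\eps}q .$$

\begin{lemma}\label{sphere}
For small $\eps$ there is an embedded sphere $S_\eps$ of least $q_\eps$-area among essential spheres. It lies in $Q'$, and satisfies $u\le C\eps$. With respect to $q$, its area is at most $A_0$, its second fundamental form is uniformly bounded, and
\begin{equation}\label{small}
\int_{S_\eps}(H^2+b^2)\to0\qquad\text{as }\eps\to0 .
\end{equation}
\end{lemma}

\noindent{\bf Proof:}
\emph{Existence.} We use the theorem of Meeks and Yau \cite[Theorem 7]{MY}. In a compact $3$-manifold with convex boundary, $\pi_2$ is generated as a $\pi_1$-module by minimal spheres $f_1,\dots,f_k$. Each $f_j$ has least area among spheres outside the submodule generated by the earlier ones. Each is embedded, or double covers a projective plane. The first essential $f_j$ therefore has least area among essential spheres. It is embedded, because such a double cover is null-homologous.

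Apply this to large compact domains in $(Q,q_\eps)$, with the metric increased near the new boundary to make it convex. At infinity, the curvature of $q_\eps$ tends to $0$ and its injectivity radius tends to $\infty$. So, by the isoperimetric inequality, essential spheres lying outside some compact set have area greater than $A_0$. The minimizers therefore meet this set, and by the monotonicity formula they stay in a fixed compact set. For large domains they are the required $S_\eps$.

\emph{Location.} Let $p$ minimize $\sigma$ on $S_\eps$. By Lemma \ref{barrier}(i), $q_\eps$ differs from the original quotient metric in every neighborhood of $p$. So $\sigma(p)\ge T_1$ for small $\eps$. As $S_\eps$ is connected and essential, it lies in $Q'$, and hence $u(p)\le\eps$. By Lemma \ref{barrier}(ii), $\sigma\ge c/\eps$ and $u\le C\eps$ on $S_\eps$.

On unit balls, $q_\eps$ is a constant multiple of a metric of uniformly bounded curvature. So the curvature estimate for stable minimal surfaces, which requires no bound on the injectivity radius \cite{RST}, bounds the second fundamental form $A$. Its derivatives are bounded by elliptic regularity.

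\emph{Proof of \eqref{small}.} Let $a_\infty$ be the infimum of the $q$-areas of essential spheres. Any fixed sphere lies in $\{\phi_\eps=0\}$ for small $\eps$. So the $q_\eps$-area of $S_\eps$ tends to $a_\infty$, while its $q$-area is at least $a_\infty$. Thus, writing $\phi=\phi_\eps$,
$$\int_{S_\eps}(e^{\phi}-1)\to0 .$$
Hence, for each $\eta>0$, the part of $S_\eps$ where $u<e^{-\eta}\eps$ has $q_\eps$-area tending to $0$. The derivatives $\varphi',\varphi''$ are bounded and vanish at $0$. By Lemma \ref{ratio} it follows that
\begin{equation}\label{dphi}
\int_{S_\eps}e^\phi\big(|d\phi|+|D^2\phi|\big)\to0 .
\end{equation}
The first variation gives $H=-\nu(\phi)$, so $\int H^2\to0$. The second variation gives
$$\int_{S_\eps}e^\phi\Big(|d_S\psi|^2-\big(|A|^2+Ric_q(\nu,\nu)-D^2\phi(\nu,\nu)\big)\psi^2\Big)\ge0 .$$
Take $\psi=u$, insert \eqref{ricnu}, and integrate by parts. The terms involving $\Delta_Su$ cancel, and we are left with
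$$\int_{S_\eps}e^\phi u^2\big(|A|^2+\tfrac12b^2\big)\le C\int_{S_\eps}e^\phi u^2\big(|d\phi|+|D^2\phi|\big)=o(\eps^2),$$
by \eqref{dphi} and the bound $u\le C\eps$. Since $b$ is bounded, and $u\ge\eps/e$ outside a set of area $o(1)$, we conclude that $\int b^2\to0$.
\qed

\begin{lemma}\label{grad}
For each $\eta>0$, the area of $S_\eps\cap\{|df|^2>3+\eta\}$ tends to $0$ as $\eps\to0$.
\end{lemma}

\noindent{\bf Proof:}
Let $\eps_j\to0$ and $p_j\in S_{\eps_j}$. Suppose that $b\to0$ uniformly on the intrinsic unit discs around $p_j$. We claim that $\limsup|df|^2(p_j)\le3$.

Pull back by the exponential map of $Q$ at $p_j$, and normalize $u(p_j)=1$, scaling $\omega$ accordingly. By Lemma \ref{ratio} there is a smooth limit, on which $\operatorname{div}(u^{-3}\nabla\omega)=0$. The differential $d\omega$ vanishes along a smooth surface, so $\omega$ is constant, by uniqueness in the Cauchy problem. Repeating this along chains of balls, with unique continuation, we find that $b\to0$ in $C^1(B_{p_j}(R))$ for every $R$.

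Put $w=|df|^2$. By \eqref{bw}, on the corresponding balls in $N$,
$$\tfrac12\Delta_gw\ge w^2-3w-o(1).$$
Let $C_0$ exceed the supremum of $w$ on $Q'$. The function $w-C_0R^{-2}\dist(p_j,\cdot)^2$ has an interior maximum in $B_{p_j}(R)$. There $\Delta_gw\le C/R$, by Laplacian comparison in the barrier sense. Hence $w(p_j)\le3+C/R+o(1)$, which proves the claim.

By the claim, there is $\eta'>0$ with the following property for small $\eps$. Every $p\in S_\eps$ with $w(p)>3+\eta$ is within intrinsic distance $1$ of a point where $b\ge\eta'$. The function $b$ is uniformly Lipschitz, and $S_\eps$ has bounded curvature. So volume comparison on $S_\eps$ gives, for intrinsic discs,
$$\operatorname{area}D_p(4)\le C(\eta)\int_{D_p(2)}b^2 .$$
Choose a maximal family of such points with disjoint discs $D_p(2)$. The discs $D_p(4)$ cover the set in question. Its area is thus at most $C(\eta)\int b^2$, which tends to $0$ by \eqref{small}.
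\qed\medskip

\noindent{\bf Proof of Theorem \ref{A}(ii).}
Apply \eqref{gb} to the sphere $S_\eps$. Lemmas \ref{ratio}, \ref{sphere} and \ref{grad} give
$$4\pi\le\int_{S_\eps}\Big(|df|^2-3+\tfrac14b^2+H\nu(f)+\tfrac14H^2\Big)\le\eta A_0+o(1)$$
for every $\eta>0$. This is impossible, so the widths are bounded.
\qed

\section{Degree of the Boundary Map.}

Let $M=B^4$ or $S^1\times B^3$, and let $G$ be the trivial group or $S^1$. Let $\mathcal M$ be the set of metrics on $Y$ with class in $\mathcal U$ in the first case, and the set of all invariant metrics in the second. Let $\widetilde{\mathcal E}$ be the space of pairs $(\gamma,[g])$, where $\gamma\in\mathcal M$ and $g$ is a $G$-invariant filling of $\gamma$. It is Hausdorff, since a limit of isometries which preserve normal coordinates is again such an isometry. By Theorem \ref{A}, the projection $\widetilde{\mathcal E}\to\mathcal M$ is proper.

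Fix $(\gamma,[g])\in\widetilde{\mathcal E}$, with $g$ in normal form. For $\gamma'$ near $\gamma$ put $\hat g_{\gamma'}=g+\chi(g_{\gamma'}-g_\gamma)$, where $\chi(t)$ cuts off to the collar. Let $\mathcal F(\gamma',h)$ be the operator \eqref{F} for this reference metric. It is a smooth map from $\mathcal M\times C^{2,\alpha}_\delta$ to $C^{0,\alpha}_\delta$.

\begin{lemma}\label{chart}
The map $(\gamma',h)\mapsto(\gamma',[\hat g_{\gamma'}+h])$ is a homeomorphism from a neighborhood of $(\gamma,0)$ in the set of $G$-invariant zeros of $\mathcal F$ onto a neighborhood of $(\gamma,[g])$ in $\widetilde{\mathcal E}$.
\end{lemma}

\noindent{\bf Proof:}
We first ignore invariance. Small zeros are Einstein, and are $C^2$ conformally compact because $\delta>2$. Steps 3 and 4 of the proof of Theorem \ref{C}, with interior regularity, show that the map is continuous.

Conversely, let $(\gamma_i,[g_i])\to(\gamma,[g])$. In normal coordinates, $g_i-\hat g_{\gamma_i}\to0$ in $C^{4,\alpha}_\delta$. So Lemma \ref{gauge} represents $[g_i]$ by zeros $h_i\to0$. The same argument applies at nearby points.

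To prove injectivity, suppose that two sequences of zeros tending to $(\gamma,0)$, with the same boundary metrics, are related by isometries $\Psi_i$ fixing $Y$. These isometries match the normal collars. By Step 4, the normal collars converge uniformly to that of $g$, so $\Psi_i\to\mathrm{id}$ uniformly there. On the core, any limit of the $\Psi_i$ is an isometry of $g$ fixing the collar, and hence is the identity. As the $\Psi_i$ are isometries, $\Psi_i\to\mathrm{id}$ uniformly in $C^{2,\alpha}$. Both $\Psi_i$ and the identity are harmonic into $\hat g_{\gamma_i}$, so $\Psi_i=\mathrm{id}$ by Lemma \ref{gauge}.

Finally, the group $G$ preserves $\hat g_{\gamma'}$ and acts on the set of small zeros. By injectivity, a zero is invariant exactly when the boundary action extends to its metric.
\qed\medskip

We need the following consequence of unique continuation at infinity \cite{An3,Bi}. If $\pi_1(M,\partial M)=0$ and $0\ne\kappa\in K$, then there is a smooth variation $\dot\gamma$ with
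\begin{equation}\label{trans}
\langle D_\gamma\mathcal F(\dot\gamma),\kappa\rangle_{L^2}\ne0 .
\end{equation}
If $\kappa$ is invariant, we may average $\dot\gamma$ over $G$. On invariant tensors, $L$ is Fredholm of index $0$, with range the annihilator of $K^G$. So finitely many invariant boundary variations make $D\mathcal F$ surjective.

\begin{proposition}\label{deg}
Suppose that $\gamma_0\in\mathcal M$ has exactly one preimage in $\widetilde{\mathcal E}$, and that $K=0$ there. Then every metric in the component of $\mathcal M$ containing $\gamma_0$ has a $G$-invariant filling on $M$.
\end{proposition}

\noindent{\bf Proof:}
Join $\gamma_0$ to the given metric by a polygonal path in $\mathcal M$. Its preimage is compact. Cover the preimage by finitely many of the charts in Lemma \ref{chart}, in each of which finitely many invariant variations make $D\mathcal F$ surjective. Take a finite-dimensional affine space of invariant tensors containing the path and all these directions.

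By properness, the path has a connected open neighborhood $\Lambda$ in this affine space whose preimage is covered by the charts. By the implicit function theorem, this preimage is a topological manifold of dimension $\dim\Lambda$. It maps properly to $\Lambda$, so the map has a degree mod $2$. It is a homeomorphism over a neighborhood of $\gamma_0$. Hence the degree is $1$, and the map is onto.
\qed\medskip

\noindent{\bf Proof of Theorem \ref{B}.}
For $M=B^4$, let $\gamma_0$ be the round metric. Its only filling is the hyperbolic metric \cite{Qi,LQS}, and $K=0$ for metrics of negative sectional curvature \cite{Le}. So Proposition \ref{deg} applies, for both choices of $G$.

When $G=S^1$, the set $\mathcal M$ is convex, which gives (ii) for $S^3$. For (i), the Yamabe-positive metrics on $S^3$ form a connected set \cite{Ma}. A scalar-flat metric on $S^3$ is not Ricci-flat, so it becomes Yamabe-positive when deformed in the direction $-Ric$, and Yamabe-negative in the opposite direction. Thus the classes of non-negative Yamabe constant form a connected subset of $\mathcal C^o$. They lie in one component of $\mathcal U$, which is the required open set.

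Now let $M=S^1\times B^3$, and let $g$ be an invariant filling of a product $d\theta^2+k$. By \eqref{nf}, the connection form is $d\theta+O(t^3)$. So $|d\omega|_q=O(t)$, and $\omega$ is bounded. Stokes' theorem gives
$$\int ub^2\,dv_q=\lim_{\tau\to0}\int_{\{t=\tau\}}\omega F=0 .$$
The quotient is simply connected, so $g=q+u^2d\theta^2$. That is, $-u^2d\tau^2+q$ is a static vacuum metric with $u>0$.

If $k$ is the unit round metric, this is anti-de Sitter space, by the uniqueness theorem of Wang \cite{Wa}. Then $g$ is a hyperbolic metric $\mathbb H^4/\Z$, and $K=0$. All conformal maps of the boundary extend to isometries of $g$, so $[g]$ is unique. Proposition \ref{deg} now gives (ii) for $S^1\times S^2$. The computation above also proves the statement on static space-times made in the Introduction.
\qed

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{equation}{0}

We collect the formulas used for circle quotients. Let $Ric_g=-3g$, and let $X$ generate a free isometric circle action. Write $g=q+u^2\vartheta^2$, where $u=|X|$ and $\vartheta$ is the connection form. Put
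$$F=d\vartheta,\qquad B=u*F,\qquad b=|B|,\qquad f=\log u .$$
By O'Neill's formulas, the Einstein equation is equivalent to
\begin{equation}\label{kk}
\Delta_qu=(3+\tfrac12b^2)u,\qquad Ric_q=-3q+u^{-1}D^2u+\tfrac12(b^2q-B\otimes B),\qquad d(u^3*F)=0 .
\end{equation}
In particular $s_q=-6+\frac32b^2$, and $|\nabla X|^2=u^2(2|df|^2+\frac12b^2)$.

Let $S$ be a surface in the quotient, with unit normal $\nu$, second fundamental form $A$ and mean curvature $H=\operatorname{div}_S\nu$. Substituting $D^2u(\nu,\nu)=\Delta_qu-\Delta_Su-H\nu(u)$ in \eqref{kk} gives
\begin{equation}\label{ricnu}
Ric_q(\nu,\nu)=T-u^{-1}\Delta_Su-H\nu(f),\qquad T=b^2-\tfrac12B(\nu)^2\ge\tfrac12b^2 .
\end{equation}
The inequality $T\ge0$ is the null energy condition for the Lorentz metric $q-u^2d\tau^2$. If $S$ moves with velocity $u\nu$, then $\dot H=-\Delta_Su-(|A|^2+Ric_q(\nu,\nu))u$ and $\dot u=u\,\nu(u)$. This gives the Raychaudhuri equation
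\begin{equation}\label{ray2}
(H/u)^{\cdot}=-|A|^2-T\le0 .
\end{equation}

The Gauss curvature of $S$ is $\frac12s_q-Ric_q(\nu,\nu)+\det A$. For closed $S$ we have $\int u^{-1}\Delta_Su=\int|d_Sf|^2$. So \eqref{ricnu} and the Gauss--Bonnet theorem give
\begin{equation}\label{gb}
2\pi\chi(S)\le\int_S\Big(|df|^2-3+\tfrac14b^2+H\nu(f)+\tfrac14H^2\Big).
\end{equation}

Finally, on the total space $\Delta_gf=3+\frac12b^2$, and the Hessian of $f$ in the direction $X/u$ equals $w=|df|^2$. Hence Bochner's formula gives
\begin{equation}\label{bw}
\tfrac12\Delta_gw\ge w^2-3w+\tfrac12\langle df,d(b^2)\rangle .
\end{equation}

\end{document}
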